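\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\D}{{\mathbf D}^b}
\newcommand{\Lot}{\otimes^{L}}
\newcommand{\sRHom}{R{\mathcal H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\coh}{H}
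\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Der}{Der}

\title[McKay Correspondence with Discrete Torsion]
{The McKay Correspondence and Ordinary Double Points for Orbifolds
with Discrete Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the three-dimensional derived McKay correspondence to
orbifolds with arbitrary discrete torsion. The crepant resolution is
replaced by a crepant partial resolution carrying a sheaf of orders,
whose exceptional divisors account for the twisted part of the chiral
number $h^{11}$. We then prove that, locally on this partial
resolution, a very general center-preserving deformation of the order
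has a center with only ordinary double points. Thus the singularities
found by Vafa and Witten in one example are the only ones that resist
both blowing up and local deformation. The derived equivalence and the
deformation theorem hold for all twisted noncommutative crepant
resolutions of threefolds.
\end{abstract}

\maketitle

\section{Introduction}

Vafa and Witten \cite{VW} found that discrete torsion changes the way
a Calabi--Yau orbifold can be desingularized. Some blow-ups are
forbidden, new deformations appear, and certain singularities survive
both operations. C\u ald\u araru, Giaquinto and Witherspoon \cite{CGW}
proposed to explain this through crossed product rings and the centers
of their deformations, and they carried out the computation for the
Klein four-group acting on $\C^3$. They also noted that the argument
which obtains chiral numbers from the derived McKay correspondence had
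no counterpart in the presence of discrete torsion. Our aim is to supply
that counterpart and to identify the surviving singularities, for every
finite group and every choice of discrete torsion in dimension three.

Let $X$ be a smooth connected quasi-projective complex threefold. Let a
finite group $G$ act faithfully on $X$, each element having determinant
$1$ on the tangent spaces at its fixed points. Let
$\alpha\in\coh^2(G,\C^\times)$, and regard $\cA=\cO_X\#_\alpha G$ as a
sheaf of algebras on $X/G$. We prove the following.

\begin{itemize}
\item[(A)] \emph{There are a projective crepant birational morphism
$f:Y\to X/G$, with $Y$ $\Q$-factorial, and a sheaf of orders $\cB$ on
$Y$, such that
\[ Rf_*:\D(\cB)\longrightarrow\D(\cO_X\#_\alpha G) \]
is an equivalence. The number of exceptional divisors of $f$ equals the
contribution of the twisted sectors to the chiral number $h^{11}$}
(Theorems \ref{mckay} and \ref{chiral}).
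\item[(B)] \emph{On every affine open subset of $Y$ with trivial
canonical bundle, a very general center-preserving formal deformation of
$\cB$ has a generic fiber whose center is smooth except for finitely
many ordinary double points} (Theorem \ref{nodes} and Corollary
\ref{both}).
\end{itemize}

Section 2 describes earlier work and Section 3 contains the definitions.
We construct $Y$ and $\cB$ in Section 4. The new difficulty is that, with
discrete torsion, strictly semistable modules occur for every stability
parameter. Consequently $Y$ is singular and is not a fine moduli space,
and the argument of Bridgeland, King and Reid does not apply. We use
instead a determinant argument and an estimate of depths. The exceptional
divisors are counted in Section 5.

In Sections 6 and 7 we prepare a supply of deformations. Section 8 then
proves a Bertini theorem for their centers: at a singular point of a very
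general deformation, either the center has an ordinary double point, or
the local quiver has no loops and no two-cycles. The second possibility
is exactly what the blow-up in (A) removes. As an application we show
that a very general member of the $51$-parameter family of deformations
of the compact orbifold of Vafa and Witten has exactly $64$ ordinary
double points. No case-by-case analysis of finite groups is used.

\section{Physical and mathematical context}

\subsection{The McKay correspondence}
When $\alpha$ is trivial, Bridgeland, King and Reid \cite{BKR} proved that
$\D(\cO_X\#G)$ is the derived category of a crepant resolution of $X/G$.
Its exceptional divisors correspond to the sectors of age one, by work of
Ito and Reid \cite{ItR}. Van den Bergh \cite[Thm.\ 6.3.1]{V2} extended
the equivalence to untwisted noncommutative crepant resolutions of
threefolds. Baranovsky and Petrov \cite{BP} proposed a twisted
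correspondence for those $\alpha$ that define a Brauer class on a
resolution. That condition excludes the examples of Vafa and Witten.
Chan \cite{Ch} proved a McKay correspondence for canonical orders on
surfaces. Le Bruyn and Symens \cite{LS} used sheaves of orders on moduli
spaces of semistable modules to construct partial desingularizations.
They showed that only ordinary double points remain in dimension three
if the scheme of semistable representations is smooth. Our construction
of $\cB$ follows theirs, but we make no smoothness assumption.

\subsection{Singularities that survive deformation}
The main example of \cite{VW} is the quotient of a product of three
elliptic curves by $\Z/2\times\Z/2$. With discrete torsion its chiral
numbers are $h^{11}=3$ and $h^{12}=51$, and Vafa and Witten predicted
that the allowed deformations retain $64$ ordinary double points.
Geometric explanations are given in \cite{AM}, in work of C\u ald\u araru
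recalled in \cite[\S2.3]{CGW}, and in \cite{KKSS}. For
$\C^3/(\Z/n\times\Z/n)$, Douglas and Fiol \cite{DF} computed the center
of a three-parameter deformation and found $n-1$ ordinary double points.
Ruan \cite{Ru} discusses the general expectation that discrete torsion
selects a desingularization by blow-ups and deformations. We know of no
earlier theorem on the resulting singularities for a general pair
$(G,\alpha)$.

\subsection{Methods}
Deforming a Calabi--Yau algebra by a potential is a standard idea
\cite{Gi,EG}. We construct such deformations by the $T^1$-lifting method
of Ran and Kawamata \cite{Ran,Ka}. In Section 8 we differentiate with
respect to generic coefficients, as in the classical proof of Bertini's
theorem. A commutative relative of our result is the reduction of
isolated threefold singularities to ordinary double points by Namikawa
and Steenbrink \cite{NS}.

\section{Definitions}

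We work over $\C$, with left modules unless otherwise stated. Let $Z$ be
a normal Gorenstein quasi-projective threefold. A \emph{Calabi--Yau
order} of degree $n$ on $Z$ is a coherent sheaf $\cA$ of
$\cO_Z$-algebras which is maximal Cohen--Macaulay, is Azumaya of rank
$n^2$ in codimension one, and has stalks of finite global dimension.
These are the twisted noncommutative crepant resolutions of \cite{V3}.
We write $\D(\cA)$ for the bounded derived category of coherent
$\cA$-modules and $K_0(\cA)$ for its Grothendieck group.

We use the following standard facts (see \cite[\S3]{IR} and \cite{SV}).
The reduced trace $\Tr:\cA\to\cO_Z$ defines a perfect pairing on $\cA$.
The locus $U$ where $\cA$ is Azumaya is the smooth locus of $Z$. Coherent
modules have, locally, projective resolutions of length at most $3$.
Finally,
\begin{equation}\label{serre}
\sRHom_Z(\sRHom_\cA(F,F'),\cO_Z)\cong\sRHom_\cA(F',F)
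\qquad(F,F'\in\D(\cA)).
\end{equation}
In particular $\Ext^i(T,F)\cong\Ext^{3-i}(F,T)^*$ if $T$ has finite
length. Put $\chi(F,T)=\sum(-1)^i\dim\Ext^i(F,T)$. The restriction of
$\chi$ to modules of finite length is the \emph{Euler form} of $\cA$. It
is skew-symmetric.

Let $\rk F$ be the rank of $F$ over $\cO_Z$. We call a module $T$ of
finite length \emph{balanced} if $\chi(F,T)=0$ for all $F\in K_0(\cA)$ of
rank zero. Since $\chi(\cA,T)=\dim T$, this is equivalent to
\begin{equation}\label{balanced}
\chi(F,T)=\frac{\rk F\cdot\dim T}{n^2}\qquad\text{for all }F\in K_0(\cA).
\end{equation}

Suppose that $\chi(F,T)=0$ for all simple modules $T$ supported at a
point $z$. A projective module over the semilocal ring $\cA_z$ is
determined by its largest semisimple quotient. Hence a finite projective
resolution $P_\bullet$ of $F$ near $z$ satisfies
\begin{equation}\label{evenodd}
\textstyle\bigoplus_iP_{2i}\cong\bigoplus_iP_{2i+1}\quad\text{near }z.
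\end{equation}

\begin{ex}\label{orbifold}
Let $X,G,\alpha$ be as in the introduction, and choose a cocycle
representing $\alpha$. The crossed product
$\cA=\cO_X\#_\alpha G=\bigoplus_g\cO_X\bar g$ has multiplication
$(p\bar g)(q\bar h)=p\,g(q)\alpha(g,h)\overline{gh}$. It is a Calabi--Yau
order of degree $|G|$ on $Z=X/G$.

A \emph{twisted sector} is a $G$-orbit of pairs $(g,W)$, where $g\neq1$
and $W$ is a connected component of $X^g$. Here $W$ is a curve or a
point. If $g$ has eigenvalues $e^{2\pi ia_j}$ along $W$, with
$0\le a_j<1$, the \emph{age} of the sector is $\sum a_j$. Curves have age
$1$. For points, $g\mapsto g^{-1}$ interchanges the ages $1$ and $2$. The
sector is \emph{$\alpha$-regular} if $\alpha(g,h)=\alpha(h,g)$ whenever
$h$ commutes with $g$ and preserves $W$. In the prescription of
\cite{VW,Ru}, the contribution of the twisted sectors to $h^{11}$ is the
number of $\alpha$-regular sectors of age one.
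\end{ex}

For any Calabi--Yau order, let $\Rep_k\to Z$ be the affine morphism
parametrizing $\cO_Z$-algebra maps from $\cA$ to $k\times k$ matrices.
Over $U$, the scheme $\Rep_n$ is a $\mathrm{PGL}_n$-torsor. Let $\cR$ be
the normalization of the closure of this torsor, and let $\cE=\cO_\cR^n$
be the tautological $\GL_n$-equivariant family of $\cA$-modules. Since
$Z$ is normal and $Z\setminus U$ has codimension at least two, the sheaf
of invariant functions on $\cR$ is $\cO_Z$. For $F\in\D(\cA)$, the
complex $\sRHom_\cA(F,\cE)$ is perfect on $\cR$, and its derived fiber at
$x$ is $\RHom_\cA(F,\cE_x)$. It is acyclic away from $\Supp F$, so its
determinant is canonically trivial there.

\begin{lem}\label{det}
Let $F$ be a coherent $\cA$-module with support of codimension at least
two, such that $\chi(F,T)=0$ for all $T$ of finite length. Then the
canonical trivialization of $\det\sRHom_\cA(F,\cE)$ extends to an
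equivariant trivialization on $\cR$.
\end{lem}

\begin{proof}
Over a neighborhood $Z'$ of a given point of $Z$, (\ref{evenodd}) gives
another equivariant trivialization. The ratio of the two is an invariant
unit over $(Z'\cap U)\setminus\Supp F$, so it comes from a unit on this
open set. The complement has codimension at least two in $Z'$, so the
unit extends to $Z'$.
\end{proof}

\section{The McKay correspondence}

Let $\cA$ be a Calabi--Yau order of degree $n$ on $Z$. The schemes
$\Rep_k$ with $k\le n$ have finitely many connected components, and the
functional $\chi(-,T)$ is constant as $T$ varies in each of them. An
abelian group is not a finite union of kernels of nonzero homomorphisms
to $\Z$. We may therefore fix $\Theta\in K_0(\cA)$ of rank zero such that
$\theta=\chi(\Theta,-)$ has this property:
\begin{equation}\label{generic}
\text{if $T\in\Rep_k$, $k\le n$ and $\theta(T)=0$, then $T$ is balanced.}
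\end{equation}
A module $T$ of finite length is \emph{semistable} if $\theta(T)=0$ and
$\theta\ge0$ on its submodules. The simple objects in the abelian
category of semistable modules are called \emph{stable}.

Form the geometric invariant theory quotient $q:\cR^{ss}\to Y$, relative
to $Z$, for the line bundle $\det\sRHom_\cA(\Theta,\cE)^{\pm1}$. As in
\cite{Ki}, one-parameter subgroups having a limit correspond to
filtrations by submodules, and the weight is the sum of the values of
$\theta$ on the terms. With the appropriate sign, $x\in\cR$ is therefore
semistable if and only if $\cE_x$ is. If the orbit of $x$ is closed in
$\cR^{ss}$, then $\cE_x$ is a direct sum of stable modules. The variety
$Y$ is normal, and $f:Y\to Z$ is projective and is an isomorphism over
$U$.

For $y\in Y$, take $x$ in the closed orbit over $y$ and write
$\cE_x=\bigoplus T_i^{\oplus m_i}$ with distinct stable modules $T_i$. We
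call the $T_i$ the \emph{factors} at $y$. They are balanced, by
(\ref{generic}). Let
\[ \cB_1=(q_*\,{\mathcal E}nd\,\cE)^{\GL_n},\qquad \cB=\cB_1^{\vee\vee}. \]
Then $\cB$ is a reflexive $\cO_Y$-order. There is a homomorphism
$\cA\to f_*\cB$, which is an isomorphism over $U$.

\begin{lem}\label{factors}
A $\cB$-module of finite length supported at $y$ is, as an $\cA$-module,
an iterated extension of factors at $y$. In particular it is balanced.
\end{lem}

\begin{proof}
It suffices to treat $\cB_1$-modules. The stabilizer of $x$ has finite
index in the connected group $\prod\GL_{m_i}$, so it equals this group.
Invariant sections extend from the closed orbit, so evaluation at $x$
maps $\cB_{1,y}$ onto $\prod\End_\C(T_i)$. If $b$ is in the kernel, the
nonleading coefficients of its characteristic polynomial are invariant
functions vanishing at $y$. Hence $b^n\in\fm_y\cB_{1,y}$. The kernel thus
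lies in the radical, and the simple modules are the $T_i$.
\end{proof}

Write $y\sim y'$ if the factors at $y$ and at $y'$ are the same.

\begin{lem}\label{orth}
The equivalence classes of $\sim$ are finite. If $y\not\sim y'$, then
$\Ext^*_\cA(T,T')=0$ for all factors $T$ at $y$ and $T'$ at $y'$.
\end{lem}

\begin{proof}
A set of factors admits finitely many choices of multiplicities, and
$\cR\to\Rep_n$ is finite. This proves the first statement.

Let $x$ lie in the closed orbit over $y$, and let $T'$ be a factor at some
point, but not at $y$. We claim that $\Ext^*(T',\cE_x)=0$. By stability
there are no nonzero maps between $T'$ and $\cE_x$ in either direction.
By (\ref{serre}), only $\Ext^1$ and $\Ext^2$ can be nonzero. Near $x$, the
complex $\sRHom_\cA(T',\cE)$ is therefore represented by a map $\varphi$
of vector bundles. This map is generically invertible, and $\det\varphi$
gives the canonical trivialization of the determinant. As $T'$ is
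balanced and the Euler form is skew-symmetric, Lemma \ref{det} applies to
$T'$. So $\det\varphi$ is a unit at $x$, which proves the claim. By
duality $\Ext^*(\cE_x,T')=0$ as well.

Next, the factors at $y$ cannot be divided into two nonempty sets with no
extensions between them. If they could, each $\cA$-module
$\cE\otimes\cO_{\cR,x}/\fm_x^k$ would split canonically into two parts. In
the limit we would obtain a nontrivial idempotent endomorphism of
$\cE\otimes\widehat\cO_{\cR,x}$ commuting with $\cA$. This is impossible,
since $\cA$ generates all endomorphisms of $\cE$ at the generic point of
$\cR$.

By the claim, a factor at $y'$ having a nonsplit extension with a factor
at $y$ is itself a factor at $y$. By the preceding paragraph, two points
with one common factor then have all factors in common. The claim now
gives the second statement.
\end{proof}

\begin{thm}\label{mckay}
The variety $Y$ is Gorenstein, $f$ is crepant, and $\cB$ is a Calabi--Yau
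order. The functor $\Phi=Rf_*:\D(\cB)\to\D(\cA)$ is an equivalence, and
$\Phi(\cB)=\cA$. Every $\cB$-module of finite length is balanced. In
particular the Euler form of $\cB$ is zero.
\end{thm}

\begin{proof}
The functor $\Phi$ has the left adjoint $\Psi=\cB\Lot_\cA-$, which takes
values in locally perfect complexes. We shall use the following
consequence of the spectral sequence for local cohomology.
\begin{itemize}
\item[$(*)$] A complex in degrees $-a,\dots,0$, with terms of depth at
least $d$ and cohomology of finite length, has cohomology only in degrees
$\ge d-a$.
\end{itemize}
Since $\cB$ is reflexive, it has depth at least $2$ at every closed
point. It has depth $3$ outside a finite set. Let $\Sigma$ be the set of
points equivalent to a point of that set. It is finite by Lemma
\ref{orth}.

\emph{Step 1.} Let $T$ be a simple $\cB$-module at $y$, let $T^*$ be the
dual right module, and put $C_T=T^*\Lot_\cA\cB$. Locally this is a complex
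of projective right $\cB$-modules in degrees $-3,\dots,0$. If $T'$ is a
simple $\cB$-module at $y'\not\sim y$, then
\[ C_T\Lot_\cB T'=\RHom_\cA(T',T)^*=0 \]
by Lemmas \ref{factors} and \ref{orth}. By Nakayama's lemma, $C_T$ is
supported on the finite equivalence class of $y$. By $(*)$, its cohomology
lies in degrees $-1$ and $0$, and lies in degree $0$ if $y\notin\Sigma$.

\emph{Step 2.} Let $M=\Psi\Phi(\cB)$. Since $\cB=\Psi(\cA)$, the counit
$M\to\cB$ splits, say $M=\cB\oplus M'$. The projection formula gives
\[ T^*\Lot_\cB M=T^*\Lot_\cA\Phi(\cB)=R\Gamma(Y,C_T). \]
The middle term is dual to $\RHom_\cA(\Phi(\cB),T)$. Since $\Phi(\cB)$ has
rank $n^2$, (\ref{balanced}) shows that its Euler characteristic is
$\dim T$. The summand $T^*\otimes_\cB\cB$ already has this dimension. If
$y\notin\Sigma$, the whole complex lies in degree $0$, and therefore
$T^*\Lot_\cB M'=0$. Thus $M'$ is supported on $\Sigma$.

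At a point of $\Sigma$, each $T^*\Lot_\cB M'$ lies in degrees $-1$ and
$0$. The minimal complex of projective modules representing the
completion of $M'$ is then concentrated in these two degrees. Applying
$(*)$ with $a=1$ and $d=2$, we get $M'=0$.

\emph{Step 3.} Now $C_T$ is a sheaf of finite length and of dimension
$\dim T$. The natural surjection $C_T\to T^*$ is therefore an isomorphism.
For any $F\in\D(\cB)$ we obtain
\[ T^*\Lot_\cB\Psi\Phi(F)=R\Gamma(Y,C_T\Lot_\cB F)\cong T^*\Lot_\cB F, \]
the last map being induced by the counit. By Nakayama's lemma the counit
is an isomorphism. So $\Phi$ is fully faithful. Moreover every object of
$\D(\cB)$ is locally perfect, so the stalks of $\cB$ have finite global
dimension.

\emph{Step 4.} Let $F$ be the cone of the unit $\cA\to\Phi(\cB)$. Then
$\Psi(F)=0$, so $\sRHom_\cA(F,\Phi(\cB))=0$. By (\ref{serre}),
$\sRHom_\cA(\Phi(\cB),F)=0$ too. Hence $F[-1]$ is a direct summand of
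$\cA$. As $F$ vanishes on $U$, it is zero. Every object of $\D(\cA)$ is
locally perfect, so the unit is an isomorphism on all objects and $\Phi$
is an equivalence.

\emph{Step 5.} Grothendieck duality and the trace pairing give
\[ \Phi(\sRHom_Y(\cB,f^!\cO_Z))\cong\sRHom_Z(\cA,\cO_Z)\cong\cA=\Phi(\cB). \]
Therefore $\sRHom_Y(\cB,f^!\cO_Z)\cong\cB$, by an isomorphism which is the
trace pairing over $U$. It follows that $\cB$ is Cohen--Macaulay, and that
the trace pairing identifies $\cB$ with the sheaf of homomorphisms from
$\cB$ to $\omega_Y\otimes f^*\omega_Z^{-1}$. The decomposition
$\cB=\cO_Y\oplus\ker\Tr$ is orthogonal. So $Y$ is Cohen--Macaulay and
$\omega_Y=f^*\omega_Z$. The trace pairing on $\cB$ is thus perfect, which
implies that $\cB$ is Azumaya in codimension one.

Finally, $\Phi$ preserves ranks and the pairing $\chi$. The last two
assertions follow from Lemma \ref{factors}.
\end{proof}

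\section{Chiral numbers}

We keep the notation of Theorem \ref{mckay}. If a $\cB$-module $H$ has
proper support of dimension at most one, let $[H]$ be the one-cycle of its
underlying $\cO_Y$-module. For an effective Cartier divisor $D$, the
Riemann--Roch theorem on curves gives
\begin{equation}\label{RR}
\chi(\cB\otimes\cO_D,H)=-D\cdot[H].
\end{equation}

\begin{lem}\label{curves}
The variety $Y$ is $\Q$-factorial. If $H$ is as above and $F$ is a
$\cB$-module with support of dimension at most one, then $\chi(F,H)=0$.
\end{lem}

\begin{proof}
Let $D$ be a prime divisor. All simple $\cB$-modules are balanced, so
(\ref{evenodd}) holds for $\cB\otimes\cO_D$ at every point. The divisor
$n^2D$ of this module is therefore locally principal.

Let $\Gamma\subset Y$ be an irreducible proper curve with generic point
$\eta$. We claim that $\cB_\eta$ has a single simple module. If $S$ and
$S'$ are distinct simple modules, then (\ref{serre}) shows that
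$\Ext^i(S,S')=0$ for $i\neq1$. Extend $S$ and $S'$ to modules on $\Gamma$,
and take the fiber of the second at a general point. This fiber is
balanced, so $\sum(-1)^i\dim_{\C(\Gamma)}\Ext^i(S,S')=0$. Hence
$\Ext^1(S,S')=0$. If there were several simple modules, the completion of
$\cB_\eta$ would thus be a nontrivial product. Its center is local, so the
claim follows.

Modules of finite length pair trivially with $F$. By the claim, it
therefore suffices to prove $\chi(F,H)=0$ for one module $H$ with support
$\Gamma$. Form $\cR$ and $\cE$ for the order $\cB$. Since $\cR\to Y$ is
surjective, $\cR$ has a point over $\eta$ with values in the function
field of a smooth proper curve $\nu:\Gamma'\to\Gamma$. Extend the
corresponding module to a vector bundle $E$ on $\Gamma'$ with an action of
$\nu^*\cB$. As $\cR\to\Rep_n$ is finite, $E$ is pulled back from $\cE$ by a
map $\Gamma'\to[\cR/\GL_n]$. The complex $\sRHom_\cB(F,E)$ on $\Gamma'$ has
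rank zero, and has trivial determinant by Lemma \ref{det}. So
$\chi(F,\nu_*E)=0$.
\end{proof}

\begin{thm}\label{chiral}
Let $\cA=\cO_X\#_\alpha G$. The number of exceptional divisors of
$f:Y\to X/G$ is the number of $\alpha$-regular twisted sectors of age one.
The number of those contracted to points is the number of such sectors
for which $W$ is a point. The Euler form of $\cA$ is zero if and only if
the latter number is zero.
\end{thm}

\begin{proof}
Let $N\subset\Hom(K_0(\cA),\Q)$ be spanned by the functionals $\chi(-,T)$
with $T$ of finite length. We compute $\dim N$ and the rank of the Euler
form in two ways.

Let $c$ and $2p$ be the numbers of $\alpha$-regular sectors for which $W$
is a curve and a point, respectively. Choose a finite central extension
$\widetilde G$ of $G$ such that $\cA$-modules are
$\widetilde G$-equivariant sheaves with a fixed central character. The
trace of $\tilde g$ on the derived fibers of such a sheaf is locally
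constant on $X^g$, and it vanishes on sectors that are not
$\alpha$-regular. Including $g=1$, these traces define a map
\[ \tau:K_0(\cA)\otimes\C\longrightarrow\C^{1+c+2p}. \]
It is surjective by the localization theorem \cite{Vi}, which identifies
$K_0^{\widetilde G}(X)\otimes\C$ with
$(\bigoplus_{\tilde g}K_0(X^{g})\otimes\C)^{\widetilde G}$. If $T$ is
induced from a representation of the stabilizer of $x\in X$, then
$\chi(F,T)$ is the inner product of its character with the character of
the derived fiber of $F$ at $x$. Hence the annihilator of $N$ is
$\ker\tau$, and $\dim N=1+c+2p$. By the Koszul resolution, $\tau(T)$ is
the character of $T$ multiplied by $\det(1-g\mid T^*_xX)$. These vectors
span the coordinates belonging to the point sectors. So the Euler form has
rank $2p$.

Now let $f$ have $e$ exceptional divisors, of which $e'$ are contracted to
points. By Theorem \ref{mckay}, $N$ is spanned by the $\cB$-modules
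supported in fibers of $f$. Let $N_d$ be spanned by those with support of
dimension at most $d$. Then $N_2=N$, and $\dim N_0=1$ because modules of
finite length are balanced.

The classes of rank zero in $K_0(\cB)\otimes\Q$ are spanned by the modules
$\cB\otimes\cO_D$ with $D$ Cartier, together with modules supported in
dimension at most one. Here we use that $Y$ is $\Q$-factorial and that
$\cB$ is Azumaya in codimension one. By (\ref{RR}) and Lemma \ref{curves},
the map $H\mapsto[H]$ identifies $N_1/N_0$ with the space of numerical
classes of curves contracted by $f$. Both $Y$ and $X/G$ are
$\Q$-factorial, and the exceptional divisors are numerically independent
over $X/G$ by the negativity lemma \cite[Lemma 3.39]{KM}. Therefore
$\dim N_1/N_0=e$.

The space $N_1$ is isotropic by Lemma \ref{curves}. The quotient $N/N_1$
is spanned by the $e'$ divisors contracted to points, and by (\ref{RR})
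these define independent functionals on $N_1$. Thus $\dim N=1+e+e'$ and
the Euler form has rank $2e'$. Comparing the two computations gives
$e'=p$ and $e=c+p$.
\end{proof}

\begin{ex}
Let the icosahedral group $G\subset\mathrm{SO}(3)$ act on $\C^3$, and let
$\alpha$ be the class of its binary cover. There are four twisted sectors,
and the sector of the involutions is the only one that is not
$\alpha$-regular. So $Y$ has three exceptional divisors, whereas a crepant
resolution has four. For $G=\Z/n\times\Z/n\subset\mathrm{SL}_3$ and
$\alpha$ of order $n$, no twisted sector is $\alpha$-regular, and
$Y=\C^3/G$.
\end{ex}

\section{Infinitesimal deformations}

From now on $A$ is a Calabi--Yau order of degree $n$ on $Z=\Spec R$, and
$\omega_R\cong R$. Then $A$ has a resolution $P$ of length $3$ by finitely
generated projective bimodules, and $\RHom_{A^e}(A,A^e)\cong A[-3]$ (see
\cite[\S7.2]{Gi} and \cite{SV}). By \cite{V1} there are natural $R$-linear
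isomorphisms
\begin{equation}\label{duality}
\HH^i(A,M)\cong\HH_{3-i}(A,M).
\end{equation}
Over the Azumaya locus, the Hochschild homology of $A$ is that of its
center \cite{CW}.

The $R$-module $\HH^1(A)$ is torsion-free. Indeed, suppose that a
derivation of $A$ is the commutator with an element $a$ of the generic
fiber. The trace-free part of $a$ lies in $A$ at each point of codimension
one, since $A$ is Azumaya there. It lies in $A$ because $A$ is reflexive.

Let $\cT$ be the torsion submodule of $\HH^2(A)$. For a crossed product it
is the sum of the twisted sectors. For $w\in A$, let $dw\in\HH_1(A)$ be
the class of $1\otimes w$, and let $\kappa_w\in\HH^2(A)$ correspond to it
under (\ref{duality}). The class $dw$ is the image of $w$ under Connes'
operator $B$. If $\Tr w=0$, then $w$ is generically a sum of commutators,
so $\kappa_w\in\cT$.

\begin{prop}\label{generate}
The $R$-module $\cT$ is generated by the classes $\kappa_w$ with
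$\Tr w=0$.
\end{prop}

\begin{proof}
Let $\gamma\in\HH_1(A)$ be torsion, and let $\fm\subset R$ be a maximal
ideal. Then $B\gamma$ is torsion in $\HH_2(A)\cong\HH^1(A)$, so
$B\gamma=0$. Since $\HH_i(A)=0$ for $i\ge4$, the class $\gamma$ extends to
a periodic cyclic cycle.

Put $\bar A=A/\fm^kA$. Periodic cyclic homology is unchanged by nilpotent
extensions \cite{Go}, so the odd periodic cyclic homology of $\bar A$
vanishes. Hence the image of $\gamma$ in $\HH_1(\bar A)$ has the form
$dw$. The kernel of $\HH_1(A,\bar A)\to\HH_1(\bar A)$ is spanned by
classes $a\otimes j$ with $j\in\fm^kA$, and such a class equals $d(aj)$.
So $\gamma=dw$ in $\HH_1(A,\bar A)$ for some $w\in A$.

The solutions $w$ form a nonempty affine subspace of the
finite-dimensional space $A/\fm^{k+1}A$. Passing to the limit, we find
$\hat w$ in the completion $\hat A$ with $\gamma=d\hat w$ in the
completion of $\HH_1(A)$. The trace gives an $R$-linear map
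$\HH_1(A)\to(\Omega^1_R)^{\vee\vee}$. It kills $\gamma$ and sends $dw$ to
$d\Tr w$. Hence $d\Tr\hat w=0$. As $\hat R$ is a normal domain of
characteristic zero, $\Tr\hat w$ is a constant, and we may assume that it
is zero.

Thus $\gamma$ is an $\fm$-adic limit of classes $dw$ with $\Tr w=0$. By
the Artin--Rees lemma, these classes span $\cT/\fm\cT$. Nakayama's lemma
completes the proof.
\end{proof}

\section{Formal deformations}

Let $A_k$ be a deformation of $A$ over $\C[t]/(t^{k+1})$, with
multiplication $\mu=\mu_0+t\mu_1+\cdots$. We allow $k=\infty$, meaning a
deformation over $\C[[t]]$. Hochschild groups are taken over the base
ring, with completed tensor products if $k=\infty$. The class of $\mu_1$
is the \emph{infinitesimal} of the deformation.

We call $A_k$ \emph{center-preserving} if every element of $R$ lifts to
its center $R_k$. In that case $R_k$ is a flat deformation of $R$, and
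$A_k$ is finite over $R_k$. For finite $k$, the algebra $A_k$ is Azumaya
over $U$. Its reduced trace extends to $\Tr:A_k\to R_k$, because $R$ has
depth at least two along $Z\setminus U$. For $k=\infty$ we take the limit
of these traces.

\begin{lem}\label{family}
The duality (\ref{duality}) extends to center-preserving deformations,
compatibly with reduction modulo powers of $t$.
\end{lem}

\begin{proof}
By flatness, $P$ lifts to a resolution of $A_k$. The bimodule
$J_k=\Ext^3_{A_k^e}(A_k,A_k^e)$ is a flat deformation of $A$, and the
other $\Ext$ groups vanish. It suffices to lift a central generator of
$J_{k-1}$ to a central element of $J_k$. The obstruction lies in
$\HH^1(A)$. On an affine open subset of $U$ it vanishes, because there
$J_k$ is the tensor product of $A_k$ with the line bundle
$\bigwedge^3\Der(R_k)$. It is therefore zero, as $\HH^1(A)$ is
torsion-free.
\end{proof}

In particular the Hochschild groups of $A_k$ are finite $R_k$-modules, and
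$\kappa_w\in\HH^2(A_k)$ is defined for $w\in A_k$. For a two-cocycle $\nu$
and $z,z'\in R_k$, put
\[ \alt(\nu)(z,z')=\nu(z,z')-\nu(z',z). \]
This depends only on the class of $\nu$. Let $\cT_k\subset\HH^2(A_k)$ be
the kernel of $\alt$. We have $\cT_0=\cT$, since at the generic point
$\alt$ identifies $\HH^2(A)$ with the space of bivectors.

\begin{lem}\label{lift}
If $w\in A_k$ and $\Tr w=0$, then $\kappa_w\in\cT_k$. For finite $k$, the
map $\cT_k\to\cT_{k-1}$ is surjective. The kernel of $\cT_\infty\to\cT$ is
$t\cT_\infty$.
\end{lem}

\begin{proof}
For finite $k$, the class $\kappa_w$ vanishes over the generic point of
$Z$, and $A_k$ embeds in its localization there. So $\alt(\kappa_w)=0$.
The case $k=\infty$ follows by reduction.

Consider the exact sequence
$0\to A_{k-1}\xrightarrow{t}A_k\to A\to0$, where $A_{k-1}=A_k$ if
$k=\infty$. An element of $\cT_k$ with zero image in $\cT$ has the form
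$t\nu$ with $\nu\in\HH^2(A_{k-1})$. Since $t\alt(\nu)=0$ in $A_k$, we have
$\nu\in\cT_{k-1}$. This proves the last assertion. Together with
Proposition \ref{generate}, it also shows by induction on finite $k$ that
the classes $\kappa_w$ with $\Tr w=0$ generate $\cT_k$. Trace-free elements
and central elements lift from $A_{k-1}$ to $A_k$, so surjectivity
follows.
\end{proof}

\begin{prop}\label{exist}
Every class in $\cT$ is the infinitesimal of a center-preserving formal
deformation of $A$.
\end{prop}

\begin{proof}
Suppose that a center-preserving $A_k$ has been constructed. If $k=0$, let
$\nu$ be a cocycle representing the given class. If $k>0$, differentiate
the associativity relation and the commutativity of $R_k$. This shows that
$\partial_t\mu$ is a cocycle on $A_{k-1}$ with class in $\cT_{k-1}$. By
Lemma \ref{lift} it lifts to a cocycle $\nu$ on $A_k$ with $\alt(\nu)=0$.

Define $\mu'$ modulo $t^{k+2}$ by $\mu'|_{t=0}=\mu_0$ and
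$\partial_t\mu'=\nu$. For the Gerstenhaber bracket we have
$\partial_t[\mu',\mu']=2[\mu',\nu]\equiv0$ modulo $t^{k+1}$. So $\mu'$ is
associative, and it defines an extension $A_{k+1}$ of $A_k$.

Let $z,z'\in A_{k+1}$ lift central elements of $A_k$. Their commutator has
the form $t^{k+1}c$. Differentiating gives
\[ (k+1)t^kc=\alt(\nu)(z,z')+[\partial_tz,z']+[z,\partial_tz']=0
\quad\text{in }A_k. \]
Thus $[z,-]=t^{k+1}\delta$, where $\delta$ is a derivation of $A$ that
vanishes on $R$. It is generically inner, hence inner, say
$\delta=[a,-]$. Then $z-t^{k+1}a$ is central.
\end{proof}

\section{The center of the deformed algebra}

Let $A_\infty$ be a center-preserving formal deformation of $A$, and let
$K=\bigcup_e\C((t^{1/e}))$. The \emph{generic fiber} is
$A_K=A_\infty\otimes_{\C[[t]]}K$. Its center is
$R_K=R_\infty\otimes_{\C[[t]]}K$. For a $K$-point $x$ of $R_K$, let
$\hat R_x$ and $\hat A_x$ be the completions at $x$.

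The ring $R_\infty[1/t]$ is a normal affinoid domain of dimension three.
So $\hat R_x$ is a normal domain of dimension three, and $\hat A_x$ is a
torsion-free order over it in a central simple algebra. The basic algebra
$B_x$ of $\hat A_x$ is the completed path algebra of a connected quiver
$Q_x$, modulo a closed ideal of relations involving only paths of length
at least two. By Lemma \ref{family}, the simple modules satisfy
$\Ext^2(S,S')\cong\Ext^1(S',S)^*$. Consequently
\begin{equation}\label{relations}
\#\{\text{minimal relations from $i$ to $j$}\}
=\#\{\text{arrows from $j$ to $i$}\}.
\end{equation}

Below, \emph{very general} means outside a countable union of
hypersurfaces.

\begin{thm}\label{nodes}
Let $V\subset\cT$ be a finite-dimensional subspace which generates $\cT$
as an $R$-module. Let $A_\infty$ be any center-preserving formal
deformation whose infinitesimal is a very general element of $V$. Then
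$A_K$ is Azumaya and $R_K$ is smooth outside a finite set of points. At
each point $x$ where $A_K$ is not Azumaya, one of the following holds.
\begin{itemize}
\item[(i)] $\hat R_x\cong K[[u_1,u_2,u_3,u_4]]/(u_1u_4-u_2u_3)$, and
$\hat A_x$ has two simple modules, of total dimension $n$.
\item[(ii)] $Q_x$ has at least two vertices, and has no loops and no
oriented two-cycles.
\end{itemize}
If the Euler form of $A$ is zero, then only \emph{(i)} occurs.
\end{thm}

\begin{proof}
\emph{Step 1.} Fix $x$, let $C=\hat A_x/\rad^2$, and let
$\varphi:A_\infty\to C$ be the natural map. We claim that
\begin{equation}\label{vanish}
\cT_\infty\longrightarrow\HH^2(A_\infty,C)\quad\text{is zero.}
\end{equation}
Let $\kappa_1,\dots,\kappa_s$ be cocycles giving a basis of $V$. In a
basis of $A$, the structure constants of $A$ and the values of the
$\kappa_i$ lie in a countable subfield $k_0\subset\C$. We may assume that
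the infinitesimal is $\sum\lambda_i\kappa_i$, where the $\lambda_i$ are
algebraically independent over $k_0$. Choose $k_0$-derivations $\xi_i$ of
$\C$ with $\xi_i(\lambda_j)=\delta_{ij}$. They act coefficientwise on
$A[[t]]$ and on $K$.

For $\xi=\xi_i$, put
\[ \mu^\xi(a,b)=\xi\mu(a,b)-\mu(\xi a,b)-\mu(a,\xi b). \]
This map is $\C[[t]]$-bilinear. Applying $\xi$ to the associativity
relation shows that it is a cocycle. Applying $\xi$ to the commutators of
central elements shows that $\alt(\mu^\xi)=0$. It is divisible by $t$, and
$\mu^{\xi_i}/t$ reduces modulo $t$ to the class of $\kappa_i$. By Lemma
\ref{lift} and Nakayama's lemma, the classes $\mu^{\xi_i}/t$ generate
$\cT_\infty$ over $R_\infty$.

The algebra $C$ is finite-dimensional over the algebraically closed field
$K$, and its radical has square zero. It is therefore determined by its
quiver and the dimensions of its simple modules. So $C=C_0\otimes_\Q K$
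for a $\Q$-algebra $C_0$, and $\xi$ acts on $C$ as a derivation. The map
$\psi=\xi\varphi-\varphi\xi$ is $\C[[t]]$-linear and $t$-adically
continuous, and it satisfies
\[ \varphi(\mu^\xi(a,b))
=\psi(a)\varphi(b)+\varphi(a)\psi(b)-\psi(\mu(a,b)). \]
Thus $\varphi\circ\mu^\xi$ is a coboundary. Since $t$ is invertible in
$C$, this proves (\ref{vanish}).

\emph{Step 2.} By Lemma \ref{lift} and duality, $dw=0$ in
$\HH_1(A_\infty,C)$ for every trace-free $w\in A_\infty$. Pairing with a
continuous $K$-linear derivation $\delta:\hat A_x\to C^*=\Hom_K(C,K)$
gives
\begin{equation}\label{pairing}
\delta(w)(1)=0.
\end{equation}
By linearity and continuity, this holds for all trace-free
$w\in\hat A_x$. Derivations extend entrywise from the basic algebra, so we
may now replace $\hat A_x$ by $B_x$ and $C$ by $B_x/\rad^2$. For a path
$p$ of length at most one, let $p^*\in C^*$ be the dual basis vector.

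Let $\ell$ be a loop at the vertex $i$, and let $e_i$ be the idempotent of
that vertex. Define a derivation of the path algebra by
$\delta(\ell)=e_i^*$, with the other arrows and the vertices sent to zero.
It kills all paths of length at least two, so it descends to $B_x$. By
(\ref{pairing}):
\begin{itemize}
\item[(a)] No loop occurs in a trace-free element of $B_x$.
\end{itemize}

Suppose that $Q_x$ has no loops, and that $ab$ is a two-cycle. By
(\ref{relations}), each minimal relation joins two distinct vertices, so no
two-cycle occurs in any relation. Define $\delta(a)=b^*$, with the other
arrows and the vertices sent to zero. The only paths of length at least two
not killed by $\delta$ are $ab$ and $ba$. So $\delta$ descends to $B_x$,
and (\ref{pairing}) gives:
\begin{itemize}
\item[(b)] If $Q_x$ has no loops, the coefficients of $ab$ and $ba$ in a
trace-free element of $B_x$ have sum zero.
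\end{itemize}

\emph{Step 3.} Each $m_i=\Tr e_i$ is a positive integer. Let $r$ be the
number of vertices of $Q_x$.

Suppose $r=1$. Applying (a) to $\ell-\Tr(\ell)/m_1$, we see that each loop
is congruent modulo $\rad^2$ to a central element. Hence $B_x=\hat R_x$.
So $\hat A_x$ is a matrix algebra, and $\hat R_x$ is regular because it has
finite global dimension.

Suppose $r\ge2$. If $\ell$ were a loop at $i$, then for $j\ne i$ the
element $\ell-\Tr(\ell)e_j/m_j$ would contradict (a). So there are no
loops. It follows that only finitely many points have $r\ge2$. Otherwise
the closed locus where $A_K$ is not Azumaya would contain a curve. At a
general point $x$ of that curve, $\hat A_x$ would map onto a matrix algebra
over $K[[u]]$, and $Q_x$ would have a loop.

Suppose $r\ge3$, and that $ab$ is a two-cycle. Choose a vertex $l$ not on
it. Then $ab-\Tr(ab)e_l/m_l$ contradicts (b). So (ii) holds.

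\emph{Step 4.} There remains the case that $r=2$ and there are arrows
$a_1,\dots,a_d$ from $1$ to $2$ and $b_1,\dots,b_{d'}$ from $2$ to $1$,
with $d,d'\ge1$. Apply (b) to
\[ a_ib_j-\Tr(a_ib_j)e_1/m_1\in e_1B_xe_1. \]
It shows that $a_ib_j$ is congruent to an element of $\hat R_xe_1$ modulo
paths of length at least four. The elements $a_ib_j$ generate $e_1B_xe_1$
topologically, so $e_1B_xe_1=\hat R_xe_1$. Likewise
$e_2B_xe_2=\hat R_xe_2$. Therefore $m_1=m_2=1$, and $B_x$ is an order in a
$2\times2$ matrix algebra. The two simple $\hat A_x$-modules have total
dimension $\Tr1=n$.

The $a_i$ are proportional over the fraction field of $\hat R_x$. Hence
\[ a_ib_ja_k=a_kb_ja_i\qquad(i<k). \]
Every path of length two is a two-cycle, so relations involve only paths
of length at least three. The displayed relations are thus part of a
minimal set. By (\ref{relations}) we get $d'\binom d2\le d'$, so $d\le2$.
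Similarly $d'\le2$.

The maximal ideal of $\hat R_x$ is generated by the $dd'$ elements
$z_{ij}$ defined by $z_{ij}e_1=a_ib_j$. Since $\dim\hat R_x=3$, we must
have $d=d'=2$. The displayed relations give $z_{11}z_{22}=z_{12}z_{21}$.
So $\hat R_x$ is a three-dimensional quotient of the three-dimensional
domain in (i), and the two are equal.

\emph{Step 5.} In case (ii), $Q_x$ has an arrow with no arrow in the
opposite direction. Two simple modules then have
$\chi(S,S')=\dim\Ext^1(S',S)-\dim\Ext^1(S,S')\neq0$. Choose lattices in
$S$ and $S'$ over some $\C[[t^{1/e}]]$. The lift of $P$ computes their
$\Ext$ groups by a finite complex of finite free modules. So the
reductions of the lattices have the same nonzero value of $\chi$, and the
Euler form of $A$ is not zero.
\end{proof}

\begin{cor}\label{both}
Let $\cA$ be any Calabi--Yau order, and let $(Y,\cB)$ be as in Theorem
\ref{mckay}. On each affine open subset of $Y$ with trivial canonical
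bundle, $\cB$ has center-preserving formal deformations as in Theorem
\ref{nodes}. The centers of their generic fibers are smooth except for
finitely many ordinary double points.

The same conclusion holds for $\cO_X\#_\alpha G$ itself if $X$ is affine,
has an invariant volume form, and has no $\alpha$-regular sector that is a
point. For example, it holds for $X=\C^3$ and all $\alpha$ when
$G\subset\mathrm{SO}(3)$.
\end{cor}

\begin{proof}
The deformations exist by Proposition \ref{exist}. The Euler form vanishes
by Theorem \ref{mckay} in the first case, and by Theorem \ref{chiral} in
the second.
\end{proof}

We finish with the compact orbifold of Vafa and Witten. Let
$X=E_1\times E_2\times E_3$ be a product of elliptic curves. Let each
nonidentity element of $G=\Z/2\times\Z/2$ negate two of the factors, let
$\alpha$ be nontrivial, and put $\cA=\cO_X\#_\alpha G$. A formal
deformation of the category of $\cA$-modules restricts to algebra
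deformations on affine open subsets, and these glue up to inner
automorphisms \cite{Lo}. Every class in the $51$-dimensional space
$\HH^2(\cA)$ is the infinitesimal of such a deformation. This follows from
the theorem that the Hochschild Lie algebra of a smooth proper Calabi--Yau
dg algebra is homotopy abelian \cite{Iw}.

\begin{cor}\label{VW}
Every formal deformation of $\cA$ with very general infinitesimal is
center-preserving. The center of its generic fiber has exactly $64$
singular points, and they are ordinary double points.
\end{cor}

\begin{proof}
At the first order where the center fails to lift, commutators of central
elements define a nonzero bivector on the smooth locus of $X/G$, as in the
proof of Proposition \ref{exist}. But
$\coh^0(X,\bigwedge^2T_X)^G=0$. So the deformation is center-preserving.

By the local computation in \cite[\S4]{CGW}, the sheaf $\cT$ is the direct
sum of the structure sheaves of the $48$ singular curves of $X/G$. The
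unit sections come from $\HH^2(\cA)$, because the local Hochschild
cohomology of each twisted sector begins in degree two. No twisted sector
is $\alpha$-regular, so the Euler form vanishes. Theorem \ref{nodes},
applied on a finite affine cover, shows that all singular points are of
type (i).

Simple $\cA$-modules have dimension $2$ or $4$. Hence each singular point
of the generic fiber carries exactly two simple modules, both of dimension
$2$. Every two-dimensional module on the generic fiber arises in this way,
and it specializes to a unique simple $\cA$-module $S$. We count the
liftings of each $S$. The first obstruction to lifting $S$ is the image of
the infinitesimal in $\Ext^2(S,S)$. As in Step 2 above, the image of
$\kappa_w$ in $\Ext^2(S,S)\cong\Ext^1(S,S)^*$ is the linear part of $w$ at
$S$.

Suppose $S$ lies on just one singular curve. Its deformation space over
$\C[[t]]$ is cut out of $\Spec\C[[u,t]]$ by one equation, which is
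divisible by $t$. The element $\ell-\Tr(\ell)e_j/m_j$ of Step 3 shows that
$\cT\to\Ext^2(S,S)$ is onto. The infinitesimal generates the fiber of
$\cT$, so the equation is $t$ times a unit. There are no liftings.

At each of the $64$ fixed points of $G$, the completion of $\cA$ is Morita
equivalent to the power series ring in three anticommuting variables
$x,y,z$. There is one simple module $S$. The elements $x,y,z$ are
trace-free, so again $\cT\to\Ext^2(S,S)$ is onto. The deformation space of
$S$ is therefore given in $\Spec\C[[x,y,z,t]]$ by equations
\[ yz=tg_1,\qquad zx=tg_2,\qquad xy=tg_3, \]
where the $g_i$ are units. In any solution $x,y,z$ have valuation $1/2$,
and Hensel's lemma gives exactly two solutions. There are thus $128$
modules, and $64$ singular points.
\end{proof}

We close with three remarks.
\begin{enumerate}
\item If $\alpha$ is trivial, then (\ref{balanced}) with $F=\cO_X$ shows
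that every factor has dimension $n$. So $\cB$ is Azumaya and $Y$ is smooth.
Theorem \ref{mckay} then gives the three-dimensional equivalence of
\cite{BKR} for $Y$, with a proof that does not use the intersection
theorem of commutative algebra.
\item The closing comments of \cite{CGW} state that ordinary double points
do not arise in the affine example studied there. They do arise, at a
point that moves with $t$. For constant parameters, the equation obtained
in \cite[\S7]{CGW} is
\[ \hat w^2=\hat x\hat y\hat z+t^2(\hat x+\hat y+\hat z)-2\sqrt{-1}\,t^3. \]
It has an ordinary double point at $\hat w=0$,
$\hat x=\hat y=\hat z=\sqrt{-1}\,t$, in agreement with Corollary
\ref{both}.
\item The results of Sections 4 and 5 are global, but Corollary \ref{both}
is local on $Y$. Theorem \ref{nodes} applies to a compact model when its
global center-preserving deformations generate the sheaf $\cT$, as they do
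in Corollary \ref{VW}. This can fail, for instance along a rational curve
on which $\cT$ has no sections. We make no assertion about the general
global deformation in that case.
\end{enumerate}

\end{document}
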